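\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}

\title{Random homomorphisms and Lipschitz functions on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A homomorphism from a graph to $\ZZ$ gives neighboring vertices consecutive heights. We prove that uniformly random homomorphisms with zero boundary conditions are localized on every bipartite quasi-transitive graph whose balls satisfy $\log|B(r)|\gg\sqrt{r\log\log r}$. This covers all groups of exponential growth, amenable or not, as well as groups of intermediate growth such as the first Grigorchuk group. Nothing is assumed about the degree or the expansion. When the growth is exponential, we bound the variance explicitly in terms of the growth rate. Localization also holds for $1$-Lipschitz functions, without bipartiteness. For $M$-Lipschitz functions we rule out delocalization on all quasi-transitive graphs of exponential growth.

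These results take localization theorems of Benjamini--H\"aggstr\"om--Mossel, Lammers--Toninelli and Heller--Spinka from trees to a broad class of graphs with cycles.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be an infinite, connected, locally finite graph. We consider two models of integer-valued height functions on $G$. A \emph{homomorphism} satisfies $|\phi(u)-\phi(v)|=1$ on every edge $uv$, and an \emph{$M$-Lipschitz function} satisfies $|\phi(u)-\phi(v)|\le M$ on every edge.

A \emph{domain} is a finite nonempty set of vertices $\Lambda$. Its boundary $\partial\Lambda$ consists of the vertices outside $\Lambda$ that have a neighbor in $\Lambda$. For homomorphisms, we require that $G$ is bipartite and that $\partial\Lambda$ lies in one bipartition class. We write $\phi_\Lambda$ for a uniformly random height function on $\Lambda\cup\partial\Lambda$ that vanishes on $\partial\Lambda$. The model is \emph{localized} if, for each vertex $v$, the variance of $\phi_\Lambda(v)$ is bounded over all domains containing $v$. It is \emph{delocalized} if $|\phi_\Lambda(v)|\to\infty$ in probability along every exhaustion of $G$ by domains.

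Heller and Spinka~\cite{HS} proved that on a tree both models are localized exactly when the tree is transient. They also showed by examples that neither implication holds for general graphs. It is natural to expect that transience does imply localization when the graph is homogeneous, as Cayley graphs are. We prove this under a lower bound on the volume growth.

Recall that $G$ is \emph{quasi-transitive} if its automorphism group has finitely many orbits on the vertices. We denote the number of orbits by $\kappa$. Write $B(v,r)$ for the ball of radius $r$ around $v$, and fix a vertex $o$.

\begin{theorem}\label{thm:main}
Let $G$ be a bipartite quasi-transitive graph such that
\begin{equation}\label{eq:growth}
\lim_{r\to\infty}\frac{\log|B(o,r)|}{\sqrt{r\log\log r}}=\infty .
\end{equation}
Then homomorphisms on $G$ are localized.
\end{theorem}

Condition~\eqref{eq:growth} holds for every group of exponential growth. Examples are hyperbolic lattices, products of trees, lamplighter groups, and finitely generated solvable or linear groups that are not virtually nilpotent. It also holds for the first Grigorchuk group, whose growth exponent is about $0.767$~\cite{EZ}. We know of no group of superpolynomial growth that violates it. Grigorchuk's gap conjecture~\cite{Gri} predicts that all such groups have $\log|B(o,r)|\ge c\sqrt r$.

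For exponential growth the bound is explicit. Define the \emph{growth rate}
\[
\gamma:=\limsup_{r\to\infty}\tfrac1r\log|B(o,r)| .
\]

\begin{theorem}\label{thm:exp}
There is a universal constant $C$ such that, on every bipartite quasi-transitive graph with $\gamma>0$, homomorphisms satisfy
\[
\var\phi_\Lambda(v)\le C(\kappa+1/\gamma)
\]
for all domains $\Lambda$ and all $v\in\Lambda$.
\end{theorem}

This is sharp up to the constant for the $3$-regular tree with each edge replaced by a path of length $L$. There $\kappa$ and $1/\gamma$ have order $L$, and so does the variance, by~\cite{HS}.

For Lipschitz functions we prove the following.

\begin{theorem}\label{thm:lip}
Let $G$ be a quasi-transitive graph.
\begin{enumerate}
\item[(a)] If \eqref{eq:growth} holds, then $1$-Lipschitz functions on $G$ are localized.
\item[(b)] If $\gamma>0$, then for every $M\ge1$ and every vertex $v$ there is an exhaustion of $G$ along which $M$-Lipschitz functions satisfy $\var\phi_\Lambda(v)\le CM^2(\kappa+1/\gamma)$, with $C$ universal. In particular, they are not delocalized.
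\end{enumerate}
\end{theorem}

\subsection{Background and discussion}

On regular trees, localization is due to Benjamini, H\"aggstr\"om and Mossel~\cite{BHM} for homomorphisms, and to Peled, Samotij and Yehudayoff~\cite{PSYtree} for Lipschitz functions. Lammers and Toninelli~\cite{LT} treated homomorphisms on trees of minimum degree three, and \cite{HS} settled all trees. Aru and Blanc~\cite{AB} studied random trees with sparse pinning. The localization proofs exploit the tree structure, mostly through a recursion for the law at the root.

For transitive graphs with cycles, the published results that we know of need a large parameter. Peled~\cite{Pel} proved localization on $\ZZ^d$ for large $d$. Flatness of finite expanders of large degree was studied in~\cite{PSYexp,KLP,DP}. The result closest to ours is that of Butler, Krishnan, Ray and Spinka~\cite{BKRS}. They treat $M$-Lipschitz functions on infinite bipartite graphs of maximum degree $d$ whose Cheeger constant is at least $4M\log(3d^4(4M+1))$. These proofs show that a typical function is close to a ground state, and they give finer information than ours. They do not apply at small degree, and the expansion hypotheses exclude amenable graphs.

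Our approach is modeled on the study of critical percolation. Hutchcroft~\cite{H16} played supermultiplicativity of connection probabilities against exponential growth. Hermon and Hutchcroft~\cite{HH} reached certain groups of intermediate growth, under a hypothesis on the heat kernel, using the two-ghost inequality of~\cite{H20}. We borrow both ideas. An inequality of van den Berg and Gandolfi~\cite{BG}, which generalizes one of Graham~\cite{Gra}, lets us multiply \emph{covariances} rather than connection probabilities. This is what allows us to assume only a bound on the volume.

Our theorems do not cover all transient transitive graphs. In particular, the proofs give nothing for graphs of polynomial growth. (Some growth assumption is necessary, since homomorphisms on $\ZZ^2$ are delocalized~\cite{CPST}.) For $M\ge2$, we do not know whether the bound in Theorem~\ref{thm:lip}(b) holds for all domains.

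\subsection{Proof outline}

Both parts of the proof compare two facts about the signs of the heights. The first is that sign covariances are supermultiplicative. If they are at least $q$ up to distance $t$, then they are at least $q^j$ up to distance $jt$. The second is that a sum of covariances is the derivative of a bounded quantity with respect to an external field. Such a sum therefore cannot be large throughout an interval of field strengths. Together these bound the volume of balls.

Suppose first that $\gamma>0$. We use a field on the boundary of a ball, which moves the surface by a bounded amount. If the height had large variance $\sigma^2$ away from the boundary, then signs at distance $c\sigma^2$ would be strongly correlated. The two facts then give $\gamma\le C/\sigma^2$. Monotonicity in the domain and transitivity turn this into Theorem~\ref{thm:exp}.

For subexponential growth, correlation up to a large fixed distance is not enough, and we study the clusters of nonzero heights. Two distinct clusters of size at least $n$ rarely come within distance $c\log n$ of each other. Suppose that the cluster of $o$ has size between $n$ and $n^2$ with probability $w$. We show that the sign covariance is then at least about $w^2$ up to distance $c\log n$, even in a field of strength $n^{-10}$. Taking almost $\log n$ steps of this length bounds the volume of a ball of radius almost $(\log n)^2$ by a power of $n$. This contradicts~\eqref{eq:growth} unless $w$ is small. Summing over scales shows that the cluster of $o$, and hence the height at $o$, is tight.

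The argument for subexponential growth needs the clusters to be finite and stable under a weak field. We arrange this by truncating the heights and adding a small, generic reward for the height zero. Both modifications are removed at the end.

\paragraph{Organization.}
Section~\ref{sec:corr} collects the correlation inequalities. Section~\ref{sec:exp} proves Theorem~\ref{thm:exp}, and Section~\ref{sec:sub} completes the proof of Theorem~\ref{thm:main}. Lipschitz functions are treated in Section~\ref{sec:lip}.

\section{Correlation inequalities}\label{sec:corr}

The results of this section are known or are small variants of known ones. We include their short proofs.

Throughout, $\Delta$ is the maximum degree of $G$ and $d$ is the graph distance. To treat both models together, we set $M=1$ and $s=2$ for homomorphisms, and $s=1$ for $M$-Lipschitz functions. Thus $s$ is the gap between consecutive possible heights at a vertex.

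The FKG inequality~\cite{FKG} concerns a probability measure on a finite distributive lattice whose weights are positive and satisfy the \emph{lattice condition} $w(a\vee b)w(a\wedge b)\ge w(a)w(b)$. It says that increasing functions are positively correlated. Consequently, reweighting by an increasing function, or conditioning on an increasing event, makes the measure stochastically larger. Decreasing functions and events make it smaller.

\subsection{Heights}

A \emph{height measure} is a probability measure on a finite family of integer-valued functions that is closed under pointwise maximum and minimum, with positive weights of the form $\prod_xw_x(\phi(x))$. It satisfies the lattice condition. For events $A$ and $B$, put
\[
\rho(A,B):=4\cov(\1_A,\1_B).
\]

\begin{lemma}[\cite{BG}]\label{lem:tri}
Under a height measure, let $A,A'$ be increasing events and let $B=\{\phi(x)\ge k\}$. Then $\rho(A,A')\ge\rho(A,B)\,\rho(B,A')\ge 0$.
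\end{lemma}

\begin{proof}
All three covariances are nonnegative by FKG, so we may assume that $0<\PP(B)<1$. Conditioning on $B$ or on its complement gives another height measure, so $A$ and $A'$ are conditionally positively correlated. The law of total covariance yields
\[
\cov(\1_A,\1_{A'})\ge\cov\big(\PP(A\mid\1_B),\PP(A'\mid\1_B)\big)
=\frac{\cov(\1_A,\1_B)\cov(\1_B,\1_{A'})}{\var\1_B}.
\]
It remains to use $\var\1_B\le1/4$.
\end{proof}

For the next lemma, compare~\cite{BHM,Kahn,She}.

\begin{lemma}\label{lem:one}
In either model, the following hold.
\begin{enumerate}
\item[(a)] If $p=\max_k\PP(\phi_\Lambda(v)=k)$, then $\var\phi_\Lambda(v)\le C/p^2$ for a universal $C$.
\item[(b)] If $x$ and $y$ are joined by a path of length $\ell$ in $\Lambda$, then $\EE(\phi_\Lambda(x)-\phi_\Lambda(y))^2\le M^2\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\partial\Lambda$ to a single vertex $\partial$.

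(a) Let $f$ be the law of $\phi_\Lambda(v)$, and let $j<k$ be in its support. Daykin's inequality~\cite{Day} states that $|X||Y|\le|X\vee Y||X\wedge Y|$ for finite subsets of a distributive lattice. Apply it to the families of height functions
\[
X=\{\phi(\partial)=s,\ \phi(v)=j+s\},\qquad Y=\{\phi(\partial)=0,\ \phi(v)=k\}.
\]
This gives $f(j)f(k)\le f(j+s)f(k-s)$. So $f$ is log-concave on a progression with step $s$, and its support has no gaps. Being symmetric, $f$ is maximal at some $k_0\in\{0,1\}$. For $n=\lceil2/p\rceil$ we have $f(k_0+ns)\le1/n\le p/2$. Log-concavity then gives $f(k_0+js)\le2p\,2^{-j/n}$ for all $j\ge0$. Hence the variance is at most $C'pn^3\le C/p^2$.

(b) For any $z$, the function $\phi_\Lambda-\phi_\Lambda(z)$ is uniform among the height functions on the identified graph that vanish at $z$. Its values are centered and, by FKG, positively correlated. Therefore $\EE(\phi_\Lambda(x)-\phi_\Lambda(y))^2$ satisfies the triangle inequality. It is at most $M^2$ on an edge.
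\end{proof}

\subsection{Absolute values}\label{sec:abs}

We now restrict to homomorphisms. Call the two bipartition classes even and odd, and call a domain \emph{even} if its boundary is even. Since the names of the classes can be swapped, it suffices to consider even domains. Every finite set is contained in an even domain, namely a suitable ball.

Let $\Lambda$ be an even domain and let $O$ be its set of odd vertices. All neighbors of an even vertex of $\Lambda$ lie in $O$. Heights on $O$ are odd, so $\sigma_x:=\operatorname{sign}\phi(x)\in\{\pm1\}$ for $x\in O$. A \emph{cluster} is a connected component of $\{\phi\ne0\}$. The cluster of $x$ is denoted by $K_x$, and we write $x\leftrightarrow y$ if $K_x=K_y$. The \emph{size} of a cluster $K$ is $\|K\|:=|K\cap O|$. A cluster $K$ has at most $\Delta\|K\|$ even vertices.

Let $N$ be the number of even vertices with nonzero height. For $\beta,\lambda\ge0$ and $H\in\{2,4,\dots\}\cup\{\infty\}$, let $\PP_{\Lambda,\beta,\lambda,H}$ be the measure on homomorphisms with $\phi=0$ on $\partial\Lambda$ and $|\phi|\le H$ that has weights
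\begin{equation}\label{eq:weight}
\exp\Big(-\beta N+\lambda\sum_{x\in O}\sigma_x\Big).
\end{equation}
This is a height measure, and $\PP_{\Lambda,0,0,\infty}$ is the law of $\phi_\Lambda$.

Given $\phi$, color each $x\in O$ with $\sigma_x=1$ green, independently with probability $1-e^{-2\lambda}$. Let $g$ be the set of green vertices and let $a=|\phi|$. A cluster is green if it meets $g$. The pair $(a,g)$ has weights
\begin{equation}\label{eq:fk}
e^{-\beta N}(e^{2\lambda}-1)^{|g|}\,2^{k(a,g)},
\end{equation}
where $k(a,g)$ counts the clusters that are not green. Given $(a,g)$, the green clusters are positive and the others have independent uniform signs. In particular, for $x,y\in O$,
\begin{equation}\label{eq:ES}
\EE\sigma_x=\PP(K_x\text{ is green}),\qquad
\EE\sigma_x\sigma_y=\PP(x\leftrightarrow y,\text{ or $K_x$ and $K_y$ are green}).
\end{equation}

To compare different domains, we extend $a$ outside $\Lambda$ by $0$ on even vertices and $1$ on odd vertices. The next lemma is the absolute-value FKG inequality of~\cite{BHM} (see also~\cite{LO}), with a field added.

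\begin{lemma}\label{lem:abs}
The function $k(a,g)$ is supermodular, so the weights \eqref{eq:fk} satisfy the lattice condition. The law of $(a,g)$ is stochastically increasing in $\Lambda$, $\lambda$ and $H$, and decreasing in $\beta$.
\end{lemma}

\begin{proof}
Let $W(a,g)$ be the space of real functions on $O$ that vanish on $g$ and are constant on the neighbors of each even vertex $z\in\Lambda$ with $a(z)>0$. Its dimension is $k(a,g)$. For two pairs with spaces $W$ and $W'$, the space of their join is $W\cap W'$ and the space of their meet contains $W+W'$. This proves supermodularity.

Monotonicity in $\beta$, $\lambda$ and $H$ follows by reweighting or conditioning. If $\Lambda\subset\Lambda'$, then conditioning the measure in $\Lambda'$ on the decreasing event $\{a=0\text{ on }\partial\Lambda\}$ produces the measure in $\Lambda$.
\end{proof}

When $G$ is quasi-transitive, we let $\Gamma$ be the group of automorphisms that preserve both bipartition classes. It maps even domains to even domains and has at most $2\kappa$ orbits. Hence every vertex is within distance $2\kappa$ of each orbit of $\Gamma$.

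\section{Localization on graphs of exponential growth}\label{sec:exp}

In this section we prove Theorem~\ref{thm:exp}. The main step applies to both models and does not use transitivity.

\begin{proposition}\label{prop:exp}
Suppose that $\Delta<\infty$ and $\gamma>0$, and let $R\ge1$ be an integer. Then there are an integer $n>R$, whose parity may be prescribed, and a vertex $v\in B(o,n-R)$, such that $\Lambda=B(o,n-1)$ satisfies
\[
\var\phi_\Lambda(v)\le CM^2(1+1/\gamma),
\]
where $C$ is universal.
\end{proposition}

\subsection{Raising the boundary}

Fix $n>R$ and let $\Lambda=B(o,n-1)$, so that $\partial\Lambda$ is the sphere of radius $n$. For $\lambda\in[0,1]$, let $\QQ_\lambda$ be the measure on height functions with boundary values in $\{0,s\}$ that has weights $\exp(\lambda|\{y\in\partial\Lambda:\phi(y)=s\}|)$. This is a height measure, and we write $\rho_\lambda$ for the associated $\rho$.

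Conditioning on the decreasing event that all boundary values are $0$ gives $\phi_\Lambda$. Conditioning on the increasing event that they are all $s$ gives $\phi_\Lambda+s$. Hence every increasing event $A$ satisfies
\begin{equation}\label{eq:sandwich}
\PP(\phi_\Lambda\in A)\le\QQ_\lambda(A)\le\PP(\phi_\Lambda+s\in A).
\end{equation}

Put $A_x=\{\phi(x)\ge1\}$ for $x\in\Lambda$, and $T_y=\{\phi(y)\ge s\}$ for $y\in\partial\Lambda$. The derivative of $\QQ_\lambda(A_o)$ in $\lambda$ is $\sum_y\cov(\1_{A_o},\1_{T_y})$. Therefore
\begin{equation}\label{eq:sum1}
\int_0^1\sum_{y\in\partial\Lambda}\rho_\lambda(A_o,T_y)\,d\lambda\le4 .
\end{equation}
We will bound each term from below by multiplying along a geodesic. The first lemma handles the steps far from the boundary.

\begin{lemma}\label{lem:bulk}
Let $\ell\ge1$, and let $x,x'$ be joined by a path of length at most $\ell$ in $\Lambda$. Suppose that
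\begin{equation}\label{eq:spread}
\max_k\PP(\phi_\Lambda(x)=k)\le\frac1{100M\sqrt\ell}.
\end{equation}
Then $\rho_\lambda(A_x,A_{x'})\ge1/2$ and $\QQ_\lambda(A_x^c)\ge3/8$.
\end{lemma}

\begin{proof}
Let $L=3M\sqrt\ell$. At most $11M\sqrt\ell$ integers $k$ have $|k|<s+L$. By symmetry, $\PP(\phi_\Lambda(x)\ge s+L)\ge(1-0.11)/2$. By symmetry, Chebyshev's inequality and Lemma~\ref{lem:one}(b), we also have $\PP(\phi_\Lambda(x)-\phi_\Lambda(x')>L)\le1/18$.

So with probability at least $3/8$, both $\phi_\Lambda(x)$ and $\phi_\Lambda(x')$ are at least $s$. With the same probability both are at most $-s$. By~\eqref{eq:sandwich}, each of $A_x\cap A_{x'}$ and $A_x^c\cap A_{x'}^c$ has $\QQ_\lambda$-probability at least $3/8$. The other two intersections have total probability at most $1/4$. The covariance is therefore at least $(3/8)^2-(1/8)^2=1/8$.
\end{proof}

The second lemma handles the last $R$ steps. Its constant is poor, but it does not depend on $n$.

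\begin{lemma}\label{lem:bdry}
There is $c=c(R,\Delta,M)>0$ with the following property. If $y\in\partial\Lambda$ and $x$ is at distance $R$ from $y$ on a geodesic from $o$ to $y$, then
\[
\rho_\lambda(A_x,T_y)\ge c\,\QQ_\lambda(A_x^c).
\]
\end{lemma}

\begin{proof}
For $z\in\Lambda\cup\partial\Lambda$, let $D(z)=n-d(o,z)$. Define $c_k=1/2$ for $k\le0$ and $c_k=c_{k-M}^\Delta/(2M+1)$ for $k\ge1$. We claim that
\begin{equation}\label{eq:ramp}
\QQ_\lambda(\phi(z)\ge k)\ge c_k\qquad\text{whenever }k\le s+MD(z).
\end{equation}
For $k\le0$ this follows from~\eqref{eq:sandwich} and symmetry. Let $k\ge1$. Each neighbor $w$ of $z$ has $k-M\le s+MD(w)$. By induction and FKG, all neighbors have height at least $k-M$ with probability at least $c_{k-M}^\Delta$. On this event, condition on all heights other than $\phi(z)$.

If $z\in\Lambda$, the value $\min_w\phi(w)+M\ge k$ is allowed at $z$, and it has conditional probability at least $1/(2M+1)$. If $z\in\partial\Lambda$, the value $s\ge k$ is allowed, because the neighbors have heights in $[1-M,1+M]$ in the Lipschitz model and in $\{1,3\}$ for homomorphisms. Since $\lambda\ge0$, this value has conditional probability at least $1/2$. This proves~\eqref{eq:ramp}.

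Next, by~\eqref{eq:sandwich} and FKG, all neighbors of $y$ have height at most $s$ with probability at least $2^{-\Delta}$. The value $0$ is then allowed at $y$, using parity in the case of homomorphisms. It has conditional probability at least $1/(1+e)$. Thus $\QQ_\lambda(T_y^c)\ge2^{-\Delta-2}$.

Finally, the event $F=\{\phi(x)\ge s+MR\}$ is contained in both $A_x$ and $T_y$. Lemma~\ref{lem:tri} gives
\[
\rho_\lambda(A_x,T_y)\ge\rho_\lambda(A_x,F)\,\rho_\lambda(F,T_y)=16\,\QQ_\lambda(F)^2\,\QQ_\lambda(A_x^c)\,\QQ_\lambda(T_y^c).
\]
As $D(x)=R$, we have $\QQ_\lambda(F)\ge c_{s+MR}$ by~\eqref{eq:ramp}.
\end{proof}

\subsection{Proof of localization}

\begin{proof}[Proof of Proposition~\ref{prop:exp}]
Let $\ell=\lceil1/\gamma\rceil$. By Lemma~\ref{lem:one}(a), it suffices to find $n>R$ of the prescribed parity and $x\in B(o,n-R)$ for which~\eqref{eq:spread} fails. Suppose that there are none, and fix $n>R$ of that parity.

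Given $y\in\partial\Lambda$, choose a geodesic from $o$ to $y$. Split all but its last $R$ edges into at most $\lceil n/\ell\rceil$ segments of length at most $\ell$. Lemmas~\ref{lem:tri}, \ref{lem:bulk} and~\ref{lem:bdry} give
\[
\rho_\lambda(A_o,T_y)\ge\tfrac38\,c\,2^{-\lceil n/\ell\rceil}\qquad\text{for all }\lambda\in[0,1].
\]
By~\eqref{eq:sum1}, the sphere of radius $n$ has at most $C'2^{n/\ell}$ vertices, where $C'$ does not depend on $n$. The next sphere is at most $\Delta$ times larger. Hence $\gamma\le(\log2)/\ell<\gamma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Let $\Lambda$ be an even domain and $u\in\Lambda$. Choose $R$ so that $\Lambda\subset B(u,R-2\kappa-1)$. Proposition~\ref{prop:exp} provides a vertex $v$ and an even domain $\Lambda'\supset B(v,R-1)$ with $\var\phi_{\Lambda'}(v)\le C(1+1/\gamma)$. After applying an element of $\Gamma$ to $v$ and $\Lambda'$, we may assume that $d(u,v)\le2\kappa$. Then $\Lambda\subset\Lambda'$. By Lemmas~\ref{lem:abs} and~\ref{lem:one}(b),
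\[
\var\phi_\Lambda(u)\le\var\phi_{\Lambda'}(u)\le2\var\phi_{\Lambda'}(v)+4\kappa. \qedhere
\]
\end{proof}

\section{Localization on graphs of intermediate growth}\label{sec:sub}

In this section we complete the proof of Theorem~\ref{thm:main}. By Theorem~\ref{thm:exp}, we may assume that $G$ satisfies~\eqref{eq:growth} and that $\gamma=0$. We take $o$ to be odd, and all domains are even. Suppose, for a contradiction, that
\begin{equation}\label{eq:deloc}
\inf_{\Lambda\ni o}\PP(|\phi_\Lambda(o)|\le L)=0\qquad\text{for every }L .
\end{equation}
It is enough to refute this. Indeed, if~\eqref{eq:deloc} fails, then Lemma~\ref{lem:one}(a) bounds the variance at $o$. Lemmas~\ref{lem:abs} and~\ref{lem:one}(b) then bound it at every other vertex.

\subsection{Proof of localization}

We use the measures of Section~\ref{sec:abs} with $\beta\in[0,1]$ and with $H$ finite, and we drop $H$ from the notation. From now on, the constants $c$, $C$ and $n_0$ depend only on $G$. In particular, they do not depend on $H$. Define
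\[
u_{\beta,\lambda}(n):=\sup_\Lambda\PP_{\Lambda,\beta,\lambda}(\|K_o\|\ge n),\qquad u_\beta(n):=u_{\beta,0}(n).
\]
By Lemma~\ref{lem:abs}, the supremum is the limit along any exhaustion.

We need three properties of these tails. The first is the only one that uses~\eqref{eq:deloc}, and the second is the only one that uses~\eqref{eq:growth}.

\begin{proposition}\label{prop:finite}
For every $H$ and $\beta$, we have $u_\beta(n)\to0$ as $n\to\infty$.
\end{proposition}

\begin{proposition}\label{prop:window}
For every $H$ and every $n\ge n_0$, the set of $\beta\in[0,1]$ for which
\[
u_\beta(n)-u_\beta(n^2)>(\log\log n)^{-3}
\]
has Lebesgue measure at most $Cn^{-6}$.
\end{proposition}

\begin{proposition}\label{prop:unpin}
If $0\le\beta'\le\beta$ and $n\le n'$, then $u_{\beta'}(n)\le u_\beta(n)+u_{\beta'}(n')+\Delta\beta n'$.
\end{proposition}

We first deduce the theorem from them.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
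Put $n_j=2^{2^j}$ for $j\ge1$, so that $n_{j+1}=n_j^2$. Let $I$ be a large integer, depending only on $G$. Fix $H$.

For $i\ge I$, the exceptional sets of Proposition~\ref{prop:window} at the scales $n_j$ with $j\ge i-1$ have total measure at most $Cn_i^{-3}$. We can therefore choose $\beta_i\in[\frac12n_i^{-2},n_i^{-2}]$ outside all of them. The sequence $\beta_i$ decreases to $0$. By Proposition~\ref{prop:finite},
\[
u_{\beta_i}(n_{i-1})=\sum_{j\ge i-1}\big(u_{\beta_i}(n_j)-u_{\beta_i}(n_{j+1})\big)\le Ci^{-2}.
\]
Let $n=n_{I-1}$. Proposition~\ref{prop:unpin}, with $n'=n_i$, gives
\[
u_{\beta_{i+1}}(n)\le u_{\beta_i}(n)+Ci^{-2}+\Delta/n_i\qquad\text{for }i\ge I.
\]
Summing, we obtain $u_{\beta_i}(n)\le C/I\le1/2$ for all $i\ge I$.

Now fix a domain $\Lambda\ni o$. Choose $H$ so large that the constraint $|\phi|\le H$ is void in $\Lambda$, and let $i\to\infty$. We find that the uniform homomorphism $\phi_\Lambda$ has $\|K_o\|\ge n$ with probability at most $1/2$. If $|\phi_\Lambda(o)|\ge2n$, then the first $2n$ vertices of a geodesic from $o$ to $\partial\Lambda$ lie in $K_o$, so $\|K_o\|\ge n$. Hence $\PP(|\phi_\Lambda(o)|<2n)\ge1/2$. Since $n$ does not depend on $\Lambda$, this contradicts~\eqref{eq:deloc}.
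\end{proof}

\subsection{Proofs of Propositions~\ref{prop:finite} and~\ref{prop:unpin}}

Here $\lambda=0$, so there are no green vertices.

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Fix a domain $\Lambda\ni o$. We show that, for all domains $\Lambda'\supset\Lambda$,
\begin{equation}\label{eq:wired}
\PP_{\Lambda',\beta,0}(K_o\not\subset\Lambda)\le\PP(|\phi_\Lambda(o)|\le H).
\end{equation}
The right side is then an upper bound on $u_\beta(n)$ for $n>|\Lambda|$, and~\eqref{eq:deloc} finishes the proof.

By monotonicity, we may assume that $\beta=0$ and that $\Lambda'$ contains all vertices within distance $H$ of $\partial\Lambda$. Let $O_0$ be the set of vertices of $\Lambda$ adjacent to $\partial\Lambda$. We change the law of $a$ in three steps, each of which makes it stochastically larger.
\begin{enumerate}
\item Keep the constraint $a\le H$ only on $\partial\Lambda$.
\item Replace the weight $2^{k(a,\emptyset)}$ by $2^{k(a,O_0)}$. The ratio is increasing in $a$, by supermodularity.
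\item Condition on the increasing event $\{a=H\text{ on }\partial\Lambda\}$. It is nonempty by the choice of $\Lambda'$.
\end{enumerate}
Afterwards, the clusters that meet $O_0$ are exactly those that meet $\partial\Lambda$. So the restriction of $a$ to $\Lambda$ receives a factor $2$ for each cluster contained in $\Lambda$. This is the law of $|\psi|$, where $\psi=\phi_\Lambda+H$.

Given $|\psi|$, the clusters that meet $\partial\Lambda$ are positive and the others have uniform signs. The probability that the cluster of $o$ meets $\partial\Lambda$ is therefore
\[
\EE\operatorname{sign}\psi(o)=\PP(\phi_\Lambda(o)>-H)-\PP(\phi_\Lambda(o)<-H)=\PP(|\phi_\Lambda(o)|<H).
\]
This proves~\eqref{eq:wired}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unpin}]
Fix $\Lambda$, put $\delta=\beta-\beta'$, and let $K$ be a possible value of $K_o$. The set $\partial K$ consists of even vertices, so $\Lambda_K=\Lambda\setminus(K\cup\partial K)$ is an even domain or is empty. Under $\PP_{\Lambda,\beta',0}$, given $K_o=K$, the heights in $\Lambda_K$ have law $\PP_{\Lambda_K,\beta',0}$. As $K$ has at most $\Delta\|K\|$ even vertices,
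\[
\frac{\PP_{\Lambda,\beta,0}(K_o=K)}{\PP_{\Lambda,\beta',0}(K_o=K)}
\ge e^{-\delta\Delta\|K\|}\,\frac{\EE_{\Lambda_K,\beta',0}\,e^{-\delta N}}{\EE_{\Lambda,\beta',0}\,e^{-\delta N}}
\ge e^{-\delta\Delta\|K\|}.
\]
The last step uses monotonicity in the domain. Summing over $K$ with $n\le\|K\|<n'$ gives
\[
\PP_{\Lambda,\beta',0}(n\le\|K_o\|<n')\le\PP_{\Lambda,\beta,0}(\|K_o\|\ge n)+\delta\Delta n'.
\]
Add $\PP_{\Lambda,\beta',0}(\|K_o\|\ge n')$ to both sides and take the supremum over $\Lambda$.
\end{proof}

\subsection{Contacts between large clusters}

An \emph{$n$-contact} is an even vertex $z\in\Lambda$ with $\phi(z)=0$ that is adjacent to two distinct clusters of size at least $n$. The following bound adapts the argument of Aizenman, Kesten and Newman~\cite{AKN}, in the two-ghost form of Hutchcroft~\cite{H20,H23}. It applies because, given the odd heights, the zeros form an independent percolation.

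\begin{lemma}\label{lem:contact}
For every domain $\Lambda$, every $\beta\in[0,1]$ and every $n\ge1$,
\[
\sum_{z\in\Lambda}\PP_{\Lambda,\beta,0}(z\text{ is an $n$-contact})\le C|\Lambda|/\sqrt n .
\]
\end{lemma}

\begin{proof}
Call an even vertex of $\Lambda$ \emph{free} if its neighbors all have height $1$ or all have height $-1$. Given the heights on $O$, the even heights are independent. For a vertex that is not free, the heights on $O$ determine whether it is zero. A free vertex is nonzero with probability $p=1/(1+e^\beta)\ge1/4$. For free $z$, put $\xi_z=\1_{\{\phi(z)\ne0\}}-p$.

For a cluster $K$, let $f(K)=\min(\|K\|,n)/n$, and let $S(K)$ be the sum of $\xi_z$ over the free vertices $z$ that have a neighbor in $K$. Let $F_z$ be the sum of $f(K)$ over the distinct clusters that contain a neighbor of $z$. We estimate in two ways the expectation of
\[
S:=\sum_{z\text{ free}}\xi_zF_z=\sum_Kf(K)S(K).
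\]

First fix $z$, condition on all other heights, and suppose that $z$ is free. Let $F_z^0$ and $F_z^1$ be the values of $F_z$ when $\phi(z)$ is zero and nonzero. Making $z$ nonzero merges the adjacent clusters, and their sizes add. Hence $F_z^1\le F_z^0$. Moreover, $F_z^1\le F_z^0-1$ if two of these clusters have size at least $n$. The conditional expectation of $\xi_zF_z$ is $p(1-p)(F_z^1-F_z^0)$, so
\[
-\EE S\ge p\sum_z\PP(z\text{ is a free $n$-contact})\ge p\,2^{-\Delta}\sum_z\PP(z\text{ is an $n$-contact}).
\]
The second inequality holds because the clusters have independent uniform signs given $|\phi|$.

On the other hand, distributing each cluster's term among its odd vertices gives
\[
|S|\le\sum_{y\in O}\frac{|S(K_y)|}{\max(n,\|K_y\|)}.
\]
Condition on the odd heights and explore $K_y$, revealing one at a time the free vertices adjacent to the part already found. This represents $S(K_y)$ as $W_T$. Here $W$ is a random walk with independent centered increments bounded by $1$, and $T\le\Delta\|K_y\|$. The term of $y$ is thus at most $\Delta\sup_t|W_t|/\max(n,t)$. By Doob's inequality,
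\[
\EE\sup_t\frac{|W_t|}{\max(n,t)}\le\sum_{j\ge0}\frac{\EE\max_{t\le2^jn}|W_t|}{2^{j-1}n}\le\frac C{\sqrt n}.
\]
Hence $\EE|S|\le C|\Lambda|/\sqrt n$.
\end{proof}

\subsection{Covariances in a weak field}

Let $X$ be the orbit of $o$ under $\Gamma$. Its vertices are odd. The events in~\eqref{eq:ES} are increasing, so for $x,y\in X$ the following limits exist along any exhaustion:
\[
m_{\beta,\lambda}:=\lim_\Lambda\EE_{\Lambda,\beta,\lambda}\,\sigma_x,\qquad
\tau_{\beta,\lambda}(x,y):=\lim_\Lambda\cov_{\Lambda,\beta,\lambda}(\sigma_x,\sigma_y).
\]
They are $\Gamma$-invariant, and $m_{\beta,\lambda}$ is increasing in $\lambda$. We have $\cov(\sigma_x,\sigma_y)=\rho(\{\phi(x)\ge1\},\{\phi(y)\ge1\})$, so Lemma~\ref{lem:tri} gives
\begin{equation}\label{eq:chain}
\tau_{\beta,\lambda}(x,z)\ge\tau_{\beta,\lambda}(x,y)\,\tau_{\beta,\lambda}(y,z)\ge0 .
\end{equation}
In finite volume, $\frac{d}{d\lambda}\EE\sigma_o=\sum_{y\in O}\cov(\sigma_o,\sigma_y)$, and all terms are nonnegative. By Fatou's lemma,
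\begin{equation}\label{eq:sum2}
\int_0^\infty\sum_{y\in X}\tau_{\beta,\lambda}(o,y)\,d\lambda\le1 .
\end{equation}

We will average over the following domains. Since $\gamma=0$, for each integer $k\ge2\kappa$ there is an even $r\ge2k$ with $|B(o,r)|\le2|B(o,r-2k)|$. Put $\Lambda_k=B(o,r)$, which is an even domain, and $X_k=X\cap B(o,r-k)$. Every vertex is within distance $2\kappa$ of $X$, so
\begin{equation}\label{eq:folner}
|X_k|\ge c|\Lambda_k|,\qquad\text{and}\qquad B(x,k)\subset\Lambda_k\quad\text{for all }x\in X_k.
\end{equation}
By monotonicity and invariance, $\PP_{\Lambda_k,\beta,\lambda}(\|K_x\|\ge n)\to u_{\beta,\lambda}(n)$ as $k\to\infty$. The convergence is uniform over $x\in X$ with $B(x,\lfloor k/2\rfloor)\subset\Lambda_k$.

\begin{lemma}\label{lem:cov}
Let $t\ge1$, and let $x,y\in X$ satisfy $d(x,y)\le t$. Then, for all $n\ge1$ and $\lambda\ge0$,
\[
\tau_{\beta,\lambda}(x,y)\ge u_\beta(n)^2-m_{\beta,\lambda}^2-C^t/\sqrt n .
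\]
\end{lemma}

\begin{proof}
Work under $\PP=\PP_{\Lambda_k,\beta,0}$ with $k\ge2t$. For each $x'\in X_k$, choose an element of $\Gamma$ that maps $x$ to $x'$, and let $y'$ be the image of $y$. Let $E_{x'}$ be the event that $K_{x'}$ and $K_{y'}$ are distinct and both have size at least $n$.

Fix a geodesic from $x'$ to $y'$. Given $a\in E_{x'}$, change the zeros of $a$ on this geodesic to $2$, one at a time. Stop just before $x'$ and $y'$ become connected. These changes are allowed, since all neighbors of a zero have $a=1$. In the resulting configuration, the next zero is an $n$-contact. Each change multiplies the weight~\eqref{eq:fk} by at least $e^{-1}2^{-\Delta}$, and each resulting configuration has at most $2^t$ preimages. Therefore
\[
\PP(E_{x'})\le C^t\sum_{z\in B(x',t)}\PP(z\text{ is an $n$-contact}).
\]
When we sum over $x'\in X_k$, each $z$ appears at most $\Delta^{t+1}$ times. By Lemma~\ref{lem:contact} and~\eqref{eq:folner}, some $x'$ has $\PP(E_{x'})\le C^t/\sqrt n$, with a larger $C$. For this $x'$, the FKG inequality for $a$ gives
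\[
\PP(x'\leftrightarrow y')\ge\PP(\|K_{x'}\|\ge n)\,\PP(\|K_{y'}\|\ge n)-C^t/\sqrt n .
\]
As $k\to\infty$, the product on the right tends to $u_\beta(n)^2$. By Lemma~\ref{lem:abs}, invariance and~\eqref{eq:ES}, the left side is at most $\lim_\Lambda\EE_{\Lambda,\beta,\lambda}\,\sigma_x\sigma_y=\tau_{\beta,\lambda}(x,y)+m_{\beta,\lambda}^2$.
\end{proof}

The next lemma says that, for most $\beta$, a weak field affects only clusters that were already large. It is a quantitative form of the classical argument that phases can coexist only where the free energy has a corner.

\begin{lemma}\label{lem:field}
For all $n\ge1$ and $\lambda\ge0$,
\[
\int_0^1\big(m_{\beta,\lambda}-u_\beta(n)\big)_+\,d\beta\le C\lambda n .
\]
\end{lemma}

\begin{proof}
Given $a$, the expectation of $\sigma_o$ is $\tanh(\lambda\|K_o\|)$. So $m_{\beta,\lambda}\le u_{\beta,\lambda}(n)+\lambda n$. It therefore suffices to bound the integral of the nonnegative difference $u_{\beta,\lambda}(n)-u_\beta(n)$.

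Work in $\Lambda_k$, and write $\EE_{\beta,\lambda}$ for the expectation there. Let $V$ be the number of odd vertices that lie in clusters of size at least $n$. It depends only on the set of nonzero even vertices. Adding one vertex to this set increases $V$ by at most $\Delta n$. Hence $\Delta nN-V$ is an increasing function of $a$, and Lemma~\ref{lem:abs} gives
\[
\EE_{\beta,\lambda}V-\EE_{\beta,0}V\le\Delta n\,(\EE_{\beta,\lambda}N-\EE_{\beta,0}N).
\]
Let $Z(\beta,\lambda)$ be the sum of the weights~\eqref{eq:weight}. Then $\EE_{\beta,\lambda}N=-\partial_\beta\log Z(\beta,\lambda)$. By symmetry, $Z(\beta,\lambda)/Z(\beta,0)=\EE_{\beta,0}\cosh(\lambda\sum_x\sigma_x)$, which lies in $[1,e^{\lambda|\Lambda_k|}]$. It follows that
\[
\int_0^1(\EE_{\beta,\lambda}N-\EE_{\beta,0}N)\,d\beta=\log\frac{Z(0,\lambda)}{Z(0,0)}-\log\frac{Z(1,\lambda)}{Z(1,0)}\le\lambda|\Lambda_k| .
\]
Each odd vertex contributes a nonnegative amount to $\EE_{\beta,\lambda}V-\EE_{\beta,0}V$. Keeping only the vertices of $X_k$ and using~\eqref{eq:folner}, we get
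\[
\int_0^1\frac1{|X_k|}\sum_{x\in X_k}\Big(\PP_{\Lambda_k,\beta,\lambda}(\|K_x\|\ge n)-\PP_{\Lambda_k,\beta,0}(\|K_x\|\ge n)\Big)\,d\beta\le C\lambda n .
\]
Now let $k\to\infty$ and use bounded convergence.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:window}}

Let $n$ be large and put $\lambda_0=n^{-10}$. Apply Lemma~\ref{lem:field} with $n^2$ in place of $n$, and then Markov's inequality. For all $\beta$ outside a set of measure at most $Cn^{-6}$, we obtain
\begin{equation}\label{eq:generic}
m_{\beta,\lambda}\le u_\beta(n^2)+n^{-2}\qquad\text{for all }\lambda\in[0,\lambda_0].
\end{equation}
Fix such a $\beta$, and suppose that $w:=u_\beta(n)-u_\beta(n^2)$ exceeds $(\log\log n)^{-3}$. We show that this is impossible for $n\ge n_0$.

Let $t=2\lfloor c\log n\rfloor$, where $c$ is small enough that the last term in Lemma~\ref{lem:cov} is at most $n^{-1/4}$. Note that $u_\beta(n)^2-u_\beta(n^2)^2\ge w^2$. By Lemma~\ref{lem:cov} and~\eqref{eq:generic}, for all $\lambda\le\lambda_0$ and all $x,y\in X$ with $d(x,y)\le t$,
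\[
\tau_{\beta,\lambda}(x,y)\ge w^2-3n^{-2}-n^{-1/4}\ge q:=(\log\log n)^{-7}.
\]

Put $j=\lfloor\log n/\log\log\log n\rfloor$, so that $q^j\ge n^{-7}$. Let $y\in X\cap B(o,jt/2)$. Divide a geodesic from $o$ to $y$ into $j$ segments of length at most $t/2$, and move each division point by at most $2\kappa$ into $X$. Consecutive points are then within distance $t/2+4\kappa\le t$. By~\eqref{eq:chain},
\[
\tau_{\beta,\lambda}(o,y)\ge q^j\ge n^{-7}\qquad\text{for all }\lambda\le\lambda_0 .
\]
Substituting this into~\eqref{eq:sum2} gives $|X\cap B(o,jt/2)|\le n^{17}$. Hence
\[
|B(o,r)|\le Cn^{17},\qquad\text{where }r=jt/2-2\kappa .
\]
The radius $r$ has order $(\log n)^2/\log\log\log n$, so $\sqrt{r\log\log r}$ has order $\log n$. Thus $\log|B(o,r)|\le C\sqrt{r\log\log r}$. This contradicts~\eqref{eq:growth} once $n$ exceeds a threshold that depends only on $G$. \qed

\section{Lipschitz functions}\label{sec:lip}

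In this section we prove Theorem~\ref{thm:lip}. Part (a) reduces to homomorphisms through a bijection of Yadin (see~\cite{Pel}). Part (b) comes from Proposition~\ref{prop:exp}.

\begin{proof}[Proof of Theorem~\ref{thm:lip}(a)]
Let $G^*$ have vertex set $V(G)\times\{0,1\}$, with $(x,0)$ adjacent to $(y,1)$ when $d(x,y)\le1$. This graph is connected, bipartite and quasi-transitive. Its ball of radius $r$ around $(o,0)$ contains $B(o,r-1)\times\{0,1\}$, so it satisfies~\eqref{eq:growth}.

Given a domain $\Lambda$ of $G$, put
\[
\Lambda^*=(\Lambda\times\{0\})\cup\big((\Lambda\cup\partial\Lambda)\times\{1\}\big).
\]
The boundary of $\Lambda^*$ lies in $V(G)\times\{0\}$ and contains $\partial\Lambda\times\{0\}$.

For $\phi:\Lambda\cup\partial\Lambda\to\ZZ$, let $\psi(x,0)$ and $\psi(x,1)$ be the even and the odd element of $\{\phi(x)-1,\phi(x)\}$. Then $\psi(x,0)=0$ exactly when $\phi(x)\in\{0,1\}$. Also, $|\phi(x)-\phi(y)|\le1$ exactly when
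\[
|\psi(x,0)-\psi(y,1)|=|\psi(x,1)-\psi(y,0)|=1 .
\]
So $\phi\mapsto\psi$ is a bijection from the $1$-Lipschitz functions with boundary values in $\{0,1\}$ to the homomorphisms on $\Lambda^*$ with zero boundary values. It satisfies $\phi(v)\le\psi(v,0)+1$.

As in~\eqref{eq:sandwich}, the uniform $1$-Lipschitz function with boundary values in $\{0,1\}$ stochastically dominates $\phi_\Lambda$. If $\psi$ is the uniform homomorphism on $\Lambda^*$, symmetry therefore gives
\[
\var\phi_\Lambda(v)=2\,\EE\big(\phi_\Lambda(v)_+\big)^2\le2\,\EE(\psi(v,0)+1)^2=2\var\psi(v,0)+2 .
\]
The right side is bounded uniformly in $\Lambda$, by Theorem~\ref{thm:main} applied to $G^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lip}(b)]
Let $R>\kappa$. Proposition~\ref{prop:exp} gives a vertex $v'$ and a domain $\Lambda\supset B(v',R-1)$ with $\var\phi_\Lambda(v')\le CM^2(1+1/\gamma)$. After applying an automorphism, we may assume that $d(v,v')\le\kappa$. Then $\Lambda\supset B(v,R-1-\kappa)$, and Lemma~\ref{lem:one}(b) gives
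\[
\var\phi_\Lambda(v)\le2CM^2(1+1/\gamma)+2M^2\kappa .
\]
Letting $R$ grow quickly enough produces an increasing sequence of such domains that exhausts $G$.
\end{proof}

\end{document}
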